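\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\prob}{\mathbb P}
\newcommand{\e}{\mathrm e}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\Ent}{Ent}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\title{Fluctuations of random surfaces in the non-smooth convex case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The covariance of a nearest neighbour random surface on the discrete torus is shown to be comparable to that of the Gaussian free field, for every even convex potential, every admissible tilt and every dimension $d\geq2$. The potential may be affine on intervals, have corners and take the value $+\infty$. In particular a uniformly random Lipschitz function has bounded variance when $d\geq 3$ and logarithmic variance when $d=2$, which answers a question of Brascamp, Lieb and Lebowitz.
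\textit{MS Classification:} 60K35 (82B24, 52A23, 60J60)
\end{abstract}

\section{Introduction}

\paragraph{Setting.}
Random surfaces with a convex interaction are a standard model for interfaces and anharmonic crystals, and they are expected to fluctuate like the Gaussian free field whatever the interaction. The model is defined as follows. Let $d\geq 2$, $L\geq 3$ and $\T=(\Z/L\Z)^d$. An edge is a pair $e=(x,y)$ in which $y-x$ is one of the $d$ coordinate vectors, and $x$ is called its base point. For $h\in\R^\T$ put $\nabla_eh=h_y-h_x$, and for $p\in\R^d$ let $p_e$ be the coordinate of $p$ in the direction of $e$.

Throughout the article $V\colon\R\to[0,+\infty]$ is even and convex, with $V(0)=0$ and $0<\int\e^{-V}<\infty$. We fix $\bar p\geq0$ such that $V$ is finite on a neighbourhood of $[-\bar p,\bar p]$. The surface with tilt $p\in[-\bar p,\bar p]^d$ is the random element $h$ of the hyperplane $\mathcal H=\{\sum_xh_x=0\}$ with density
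\[
\frac{\e^{-H(h)}}{Z_L(p)},\qquad\text{where}\quad H(h)=\sum_eV(\eta_e)\quad\text{and}\quad \eta_e=p_e+\nabla_eh .
\]
The letters $c,C$ denote positive constants that depend only on $d$, $V$ and $\bar p$.

When $V''\geq c$, the Brascamp--Lieb inequality~\cite{BL} bounds the covariance of $h$ by that of the free field. The example to keep in mind here is at the opposite extreme. The \emph{hammock} potential equals $0$ on $[-1,1]$ and $+\infty$ elsewhere, so that for $p=0$ the surface is uniform on the polytope of $1$-Lipschitz functions. The Hessian of $H$ then vanishes almost surely. In 1975 Brascamp, Lieb and Lebowitz~\cite{BLL} asked how much this surface fluctuates. See also the open problems in~\cite{velenik,MP}.

\paragraph{Main results.}
Let $\Delta$ be the Laplacian of $\T$, so that $\langle g,-\Delta g\rangle=\sum_e(\nabla_eg)^2$.

\begin{thm}\label{thm:main}
For every $f\in\R^\T$ with $\sum_xf_x=0$,
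\[
c\,\langle f,(-\Delta)^{-1}f\rangle\leq\var\langle f,h\rangle\leq C\,\langle f,(-\Delta)^{-1}f\rangle .
\]
In particular, for $x\neq y$ the variance of $h_x-h_y$ is of order $\log(1+\mathrm{dist}(x,y))$ if $d=2$, and of order $1$ if $d\geq3$.
\end{thm}

The upper bound is a special case of an inequality for nonlinear observables, which serves as a substitute for the Brascamp--Lieb inequality. We write $\Vert\cdot\Vert_s$ for the $L^s$ norm of a random variable.

\begin{thm}\label{thm:BL}
Let $G$ be a smooth function of $\eta=(\eta_e)$ with bounded derivatives. For every $s>2$,
\[
\var G(\eta)\leq C_s\sum_e\Vert\partial_eG(\eta)\Vert_s^2
\quad\text{and}\quad
\Vert G(\eta)-\E G(\eta)\Vert_s\leq Cs^C\Big(\sum_e\sup\vert\partial_eG\vert^2\Big)^{1/2},
\]
where $C_s$ depends only on $d,V,\bar p$ and $s$.
\end{thm}

\begin{rem}
Taking $s$ of order $\log L$ shows that $\max_x\vert h_x\vert\leq(\log L)^C$ with probability tending to $1$. We do not prove that the rescaled surface converges to the free field.
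\end{rem}

The same proof gives information on the surface tension $\sigma_L(p)=-L^{-d}\log Z_L(p)$.

\begin{thm}\label{thm:tension}
For $L\geq C$ the function $p\mapsto\sigma_L(p)-c\vert p\vert^2$ is convex on $[-\bar p,\bar p]^d$.
\end{thm}

Lastly, the upper bounds do not require periodicity.

\begin{thm}\label{thm:box}
Let $D=\{1,\dotsc,L\}^d\subset\Z^d$. Let $h$ vanish outside $D$ and have density proportional to $\exp(-\sum V(\nabla_eh))$ on $\R^D$, where the sum is over the edges that meet $D$. Then the conclusions of Theorem~\ref{thm:BL} hold, and for every $f\in\R^D$
\[
\var\langle f,h\rangle\leq C\,\langle f,(-\Delta_D)^{-1}f\rangle ,
\]
where $\Delta_D$ is the Dirichlet Laplacian.
\end{thm}

Our starting point is Lehec's analysis~\cite{lehec} of the Langevin algorithm for a non-smooth convex potential on a convex set. He replaces all assumptions on the Hessian by two first order facts. The gradient of a convex function is monotone, so the drift can only bring two coupled trajectories closer. And the local time at the boundary is at most proportional to the dimension, by It\^o's formula for the squared distance to an interior point.

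For a surface the dimension is the number of sites, so the second fact says that the mean force carried by an edge is bounded. This is our only a priori estimate on the torus. Log-concavity turns it into a product bound for the gradients, which does the job usually done by reflection positivity and is valid at every tilt. As for the first fact, the monotonicity term is discarded in~\cite{lehec} because it has the right sign. Here we keep its infinitesimal version, and use the product bound to show that, once the surface is allowed to move locally, it dominates a weighted Dirichlet form on $\T$.

\paragraph{Related works.}
Upper bounds on the variance beyond the uniformly convex case go back to~\cite{BLL}, and to Bricmont, Fontaine and Lebowitz~\cite{BFL} for $V(t)=\vert t\vert$. Magazinov and Peled~\cite{MaP} bounded the variance of the heights at zero tilt when $V''>0$ almost everywhere. They combine a quantile form of the Brascamp--Lieb inequality with percolation of the edges where $V''$ is not small. Dario~\cite{dario} allowed $V''$ to vanish on a compact set, for smooth potentials whose second derivative grows like a power. He uses the fact that the Langevin dynamics keeps returning to the region where $V''>0$. Both of these ideas have a counterpart in Section~\ref{sec:upper}. Sellke~\cite{sellke} proved localization on transient graphs for potentials, not necessarily convex, with $V'(t)\geq\min(\varepsilon t,(1+\varepsilon)/t)$ for $t>0$.

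None of these results applies to the hammock potential. For that model Mi\l o\'s and Peled~\cite{MP} proved the logarithmic lower bound for $d=2$ at zero tilt, and Peled~\cite{peled} proved localization when $d$ is sufficiently large. Bounds on the probability that many edges are nearly extremal were obtained at zero tilt in~\cite{MP} by reflection positivity and in~\cite{CAP} by a cluster algorithm. Strict convexity of the limiting surface tension is due to Sheffield~\cite{sheffield}. For uniform convexity when $V''$ is bounded above and below see~\cite{DGI}.

As far as we know (very recent preprints may have escaped us), the upper bound for the hammock potential on these lattices was open in low dimensions, and Theorems~\ref{thm:main}--\ref{thm:box} were not known for general convex potentials.

\section{The Langevin diffusion of the surface}

We first reduce to smooth potentials. Let $V_\varepsilon$ be the convolution of $t\mapsto\inf_s\{V(s)+\vert t-s\vert/\varepsilon\}$ with an even smooth probability density supported on $[-\varepsilon,\varepsilon]$. This function is even, convex and nonnegative, and its derivatives of order at least one are bounded. It converges to $V$ as $\varepsilon\to0$, except possibly at two points. Any inequality $V(t)\geq m\vert t\vert-m'$ is inherited by $V_\varepsilon$ when $\varepsilon\leq1/m$. Hence there is $\delta>0$ such that for all small $\varepsilon$
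\begin{equation}\label{eq:V}
V_\varepsilon(t)\geq c\vert t\vert-C\ \text{ on }\R,\qquad V_\varepsilon\leq C\ \text{ on }[-\bar p-\delta,\bar p+\delta].
\end{equation}
By dominated convergence at fixed $L$, it suffices to prove the theorems for $V_\varepsilon$ with constants independent of $\varepsilon$. From now on $V$ stands for $V_\varepsilon$ and $V_0$ for the original potential.

Functions on $\mathcal H$ are extended to $\R^\T$ so as to be invariant under the addition of constants. We write $\partial_x$ for the derivative in $h_x$ and $\partial=(\partial_x)_{x\in\T}$. The Langevin diffusion is
\[
dX_t=dB_t-\tfrac12\,\partial H(X_t)\,dt,
\]
where $(B_t)$ is a standard Brownian motion in $\mathcal H$. It is reversible and ergodic for the law of $h$, and we denote its semigroup by $(P_t)$.

The first lemma is the stationary form of the local time estimate~\cite[Lemma~6]{lehec}. For the hammock potential, $\vert V'(\eta_e)\vert$ plays the role of the local time on the two facets $\{\eta_e=\pm1\}$.

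\begin{lem}\label{lem:force}
For every edge $e$ we have $\E[V(\eta_e)+\vert V'(\eta_e)\vert]\leq C$.
\end{lem}

\begin{proof}
Start the diffusion at equilibrium and let $n=L^d-1$. By It\^o's formula the drift of $\vert X_t\vert^2$ is $n-\langle X_t,\partial H(X_t)\rangle$. Its mean is zero, that is
\[
\sum_e\E[(\eta_e-p_e)V'(\eta_e)]=n .
\]
The tangent to $V$ at $t$ lies below $V$ at the points $p_e\pm\delta$, so
\[
(t-p_e)V'(t)\geq V(t)+\delta\vert V'(t)\vert-C .
\]
The lemma follows, because the law of $\eta_e$ depends only on the direction of $e$ and there are $L^d$ edges in each direction.
\end{proof}

For a bounded Lipschitz map $u\colon\mathcal H\to\R^\T$ define
\[
\mathcal E(u)=\E\Big[\sum_x\vert\partial u_x\vert^2+\sum_eV''(\eta_e)(\nabla_eu)^2\Big].
\]
The second sum is the rate at which monotonicity of $\partial H$ reduces the squared distance between two trajectories that share the same noise and differ by an infinitesimal $u$. The next formula is the variational form of the Helffer--Sj\"ostrand representation~\cite{HS,NS}. We recall its proof.

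\begin{lem}\label{lem:HS}
If $F$ is smooth with bounded derivatives, then $\var F=\sup_u\{2\,\E\langle\partial F,u\rangle-\mathcal E(u)\}$.
\end{lem}

\begin{proof}
Put $\partial^*u=\sum_x(u_x\partial_xH-\partial_xu_x)$. Integrating by parts gives $\E\,\partial^*u=0$, $\E\langle\partial F,u\rangle=\E[F\,\partial^*u]$ and
\[
\E(\partial^*u)^2=\E\Big[\sum_{x,y}\partial_xu_y\,\partial_yu_x+\sum_eV''(\eta_e)(\nabla_eu)^2\Big]\leq\mathcal E(u),
\]
with equality if $u$ is a gradient. (For Lipschitz $u$, mollify first.) By Cauchy--Schwarz
\begin{equation}\label{eq:CR}
(\E\langle\partial F,u\rangle)^2\leq\var(F)\,\mathcal E(u),
\end{equation}
so the supremum is at most $\var F$. Now take $u=\frac12\int_0^T\partial P_tF\,dt$. This map is bounded, since parallel coupling and monotonicity show that $P_t$ does not increase Lipschitz constants. It is Lipschitz since $H$ has bounded derivatives. Finally $\partial^*u=F-P_TF$ tends to $F-\E F$ in $L^2$ as $T\to\infty$, which gives equality.
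\end{proof}

\section{A product bound for the gradients}

The purpose of this section is to turn Lemma~\ref{lem:force} into a Peierls estimate.

\begin{lem}\label{lem:product}
There are constants $c_1,C_1$ such that, with $q=C_1\e^{-c_1V}$, the following holds. If a set of edges $\mathcal F$ contains no cycle, then the density $\rho$ of $(\eta_e)_{e\in\mathcal F}$ satisfies $\rho(y)\leq\prod_{e\in\mathcal F}q(y_e)$.
\end{lem}

\begin{proof}
Let $k=\vert\mathcal F\vert$ and $Y=(\eta_e)_{e\in\mathcal F}$. We first bound the entropy $\Ent(Y)=-\E\log\rho(Y)$ from below. Complete $\mathcal F$ to a spanning tree with root $o$, use the coordinates $h_x-h_o$, and let $x(e)$ be the endpoint of $e$ farther from the root. When the other heights are fixed, the map from the heights at the sites $x(e)$, $e\in\mathcal F$, to $Y$ is affine with determinant $\pm1$. By the chain rule, and since conditioning reduces entropy,
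\[
\Ent(Y)\geq-\sum_{e\in\mathcal F}\E\log m_{x(e)},
\]
where $m_x$ is the maximum of the conditional density of the height at $x$ given all the others. That density is unimodal, so $2m_x$ is its total variation. Thus $2\,\E m_x=\E\vert\partial_xH\vert\leq C$ by Lemma~\ref{lem:force}, and Jensen's inequality gives $\Ent(Y)\geq-Ck$.

By Pr\'ekopa's theorem $\rho(y)=\exp(-\sum_{e\in\mathcal F}V(y_e)-W(y))$ with $W$ convex. We average the tangent planes of $W$, in the spirit of Fradelizi's bound~\cite{frad} on the maximum of a log-concave density:
\[
W(y)\geq\E\big[W(Y)+\langle\nabla W(Y),y-Y\rangle\big].
\]
Let $b_e=\E V'(\eta_e)$. Integration by parts gives $\E\,\partial_eW(Y)=-b_e$ and $\E[Y_e\,\partial_eW(Y)]=1-\E[Y_eV'(Y_e)]$. Since $tV'(t)-V(t)\geq-V(0)$, we obtain
\[
W(y)\geq\Ent(Y)-k-kV(0)-\sum_{e\in\mathcal F}b_ey_e\geq-Ck-\sum_{e\in\mathcal F}b_ey_e .
\]

It remains to check that $\vert b_et\vert\leq(1-c_1)V(t)+C$ for all $t$. If $V_0(t)/t\to\infty$ as $t\to\infty$, this follows from $\vert b_e\vert\leq C$. Otherwise $V_0(t)/t$ has a finite limit $\ell>0$, and $\vert V'\vert\leq\ell$. Moving one height by $s$ changes $H$ by at most $2d\ell\vert s\vert$. With $s=2\,\E\vert\eta_e\vert\leq C$ this gives
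\[
\prob(\eta_e\leq0)\geq\e^{-2d\ell s}\,\prob(\eta_e\leq s)\geq c .
\]
As $V'\leq0$ on the negative half-line, $b_e\leq(1-c)\ell$. Similarly $b_e\geq-(1-c)\ell$. The claim now follows from $V(t)\geq(1-c/2)\ell\vert t\vert-C$.
\end{proof}

In particular every $\eta_e$ has exponential tails. We need two more estimates on $q$. Let $M\geq V(0)+1$ be a large constant and define $\beta>0$ by $V(\beta)=M$. Convexity gives $q(t)\leq q(\beta)\e^{-s(t-\beta)}$ with $s=c_1V'(\beta)$. We can therefore fix $M$ so that
\[
\int\e^{s(t-\beta)/2}q(t)\,dt\leq\sqrt{q(\beta)}\int\sqrt q\leq\frac14 .
\]
Then $c\leq\beta\leq C$ and $V'(\beta)\geq1/\beta\geq c$. Set $\theta=\min(s/2,4C_1)$, so that $c\leq\theta\leq C$. We have
\begin{equation}\label{eq:theta}
\int\e^{\theta(t-\beta)}q(t)\,dt\leq\frac12 .
\end{equation}
Indeed, when $\theta=4C_1$ each of the half-lines $t\leq\beta$ and $t\geq\beta$ contributes at most $1/4$.

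Next, for small $\kappa>0$ define $a=a(\kappa)>0$ by $V(a+\kappa)=1/\kappa$. Then $\beta\leq a+\kappa\leq C/\kappa$, and
\begin{equation}\label{eq:kappa}
\int_{\vert t\vert\geq a-\kappa}q\leq4C_1\kappa+C\e^{-c_1/(2\kappa)}\leq C\kappa,\qquad V'(a)\leq\kappa^{-2},
\end{equation}
with $C$ independent of $\kappa$.

Let $r\geq4$ be an integer and suppose $L>4r$. Distances are graph distances. For an edge $e$ with base point $x$, let $B_e=\{z:\mathrm{dist}(x,z)<r\}$. In local coordinates around $x$ put $\tilde h_z=h_z+\langle p,z\rangle$, so that $\nabla\tilde h=\eta$. We say that $e$ is \emph{good} if
\begin{enumerate}
\item $\vert\tilde h_z-\tilde h_x\vert\leq\beta(r-3)$ for every $z$ at distance $r$ from $x$, and
\item $\vert\eta_{e'}\vert\leq a$ for every edge $e'$ that meets $B_e$.
\end{enumerate}
A \emph{chain} is a sequence of edges whose base points are at mutual distances greater than $2r$, with consecutive base points at distance at most $2r+2$.

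\begin{lem}\label{lem:peierls}
One can choose $r$ and $\kappa$, depending only on $d,V_0,\bar p$, so that for every edge $e$ and every $k\geq1$
\[
\sum\prob(\text{at least $k/4$ edges of the chain are not good})\leq2^{-k},
\]
where the sum is over the chains of length $k$ that start with $e$.
\end{lem}

\begin{proof}
In this proof the constants do not depend on $r$ or $\kappa$. Fix a geodesic from $x$ to each site at distance $r$. An edge that is not good has one of at most $Cr^d$ witnesses. A witness is either an edge $e'$ with $\vert\eta_{e'}\vert>a$, or one of these geodesics, traversed in one of its two directions, along which $\tilde h$ increases by more than $\beta(r-3)$.

For the measure $\prod q(y_{e'})\,dy_{e'}$ on the edges of the witness, the first event has mass at most $C\kappa$ by~\eqref{eq:kappa}. The second has mass at most $\e^{3\theta\beta}2^{-r}$, by~\eqref{eq:theta} and the evenness of $q$. Witnesses of distinct edges of a chain have no common vertex, so their union has no cycle. By Lemma~\ref{lem:product}, the probability that $j$ given edges of a chain all fail to be good is at most $\pi^j$, where $\pi=Cr^d(2^{-r}+\kappa)$.

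There are at most $(Cr^d)^k$ chains. If $\pi\leq1$, the sum is thus at most $(2Cr^d\pi^{1/4})^k$. Take $r$ large and then $\kappa$ small.
\end{proof}

The values of $r$ and $\kappa$ stay fixed until the end of the next section.

\section{The upper bound on the fluctuations}\label{sec:upper}

We now prove Theorems~\ref{thm:BL} and~\ref{thm:tension}. In view of Lemma~\ref{lem:HS}, the task is to bound $\mathcal E(u)$ from below.

Let $\Lambda\subset\T$ and $o\notin\Lambda$. Write $\E_\Lambda$, $\prob_\Lambda$ and $\var_\Lambda$ for the conditional quantities given $(h_z-h_o)_{z\notin\Lambda}$. They do not depend on the choice of $o$. The conditional law of $(h_x-h_o)_{x\in\Lambda}$ is log-concave, with density proportional to $\exp(-\sum V(\eta_e))$, the sum being over the edges that meet $\Lambda$. Set
\[
v_\Lambda=1+\sum_{x\in\Lambda}\var_\Lambda(h_x-h_o).
\]
The Poincar\'e constant of a log-concave probability measure is at most a universal multiple of the trace of its covariance matrix~\cite{KLS,bobkov}. With $\partial_\Lambda=(\partial_x)_{x\in\Lambda}$ this reads
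\begin{equation}\label{eq:poincare}
\var_\Lambda g\leq Cv_\Lambda\,\E_\Lambda\vert\partial_\Lambda g\vert^2 .
\end{equation}
For an edge $e$ meeting $\Lambda$ and a bounded Lipschitz function $g$, define
\[
Q_e(g)=\E_\Lambda\big[\vert\partial_\Lambda g\vert^2+V''(\eta_e)g^2\big],\qquad\lambda_e=\inf\{Q_e(g):\E_\Lambda g=1\}.
\]
The number $\lambda_e$ depends on the configuration outside $\Lambda$, and should be thought of as the conductance of $e$. By~\eqref{eq:poincare},
\begin{equation}\label{eq:cond}
\E_\Lambda g^2\leq(\lambda_e^{-1}+Cv_\Lambda)\,Q_e(g).
\end{equation}
The next two lemmas show that good edges conduct, and that every cut contains an edge that conducts.

\begin{lem}\label{lem:good}
If $B_e\subset\Lambda$, then $\lambda_e\geq c\,\prob_\Lambda(e\text{ is good})/v_\Lambda$.
\end{lem}

\begin{proof}
Write $e=(x,y)$ and $B=B_e$, and fix a configuration for which $e$ is good. We modify it inside $B$. Let $\psi_z$ be the median of the three numbers
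\[
\tilde h_z\quad\text{and}\quad\tilde h_x\pm\beta\,(\mathrm{dist}(x,z)-3)_+ .
\]
Then $\psi=\tilde h$ at distance $r$ from $x$, and $\psi$ is constant within distance $3$ of $x$. On the edges meeting $B$ we have $\vert\nabla\psi\vert\leq\max(a,\beta)\leq a+\kappa$. Let $\alpha=\beta/(3(a+\kappa))$ and consider the cube of configurations
\[
\zeta=(1-\alpha)\psi+\alpha(\tilde h+\xi),\qquad\xi\in[-\kappa/2,\kappa/2]^B .
\]
They satisfy $\vert\nabla\zeta\vert\leq a+\kappa$ on the edges meeting $B$, and $\vert\nabla\zeta\vert\leq\beta/3$ within distance $3$ of $x$.

Let $\chi=\frac12(\one_y-\one_x)$. Then $\nabla_e\chi=1$, and $\vert\nabla\chi\vert\leq\frac12$ on all other edges. Let $\mathcal K\subset\R^B$ be the set of all $\zeta+t\chi$ with $\zeta$ in the cube and $\vert\nabla_e\zeta+t\vert\leq\beta$. Since $\vert t\vert\leq4\beta/3$, every gradient affected by $t$ stays in $[-\beta,\beta]$. So on $\mathcal K$ we have $V\leq1/\kappa$ on every edge meeting $B$. The normalizing constant of $\prob_B$ is at most $(\int\e^{-V})^{\vert B\vert}\leq C$, as one sees by keeping only the edges of a spanning forest rooted outside $B$. Therefore the density of $\prob_B$ is at least $c$ on $\mathcal K$. The volume of $\mathcal K$ is also at least $c$, since it contains the cube.

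The set $\mathcal K$ is a union of segments parallel to $\chi$, along each of which $\eta_e$ runs through all of $[-\beta,\beta]$. For a Lipschitz function $\varphi$ on this interval,
\[
\max\varphi^2\leq2\min\varphi^2+4\beta\int_{-\beta}^\beta\varphi'^2\leq\frac1{V'(\beta)}\int_{-\beta}^\beta V''\varphi^2+4\beta\int_{-\beta}^\beta\varphi'^2 .
\]
Integrating over the segments gives $\int_{\mathcal K}g^2\leq C\,\E_B[\vert\partial_\Lambda g\vert^2+V''(\eta_e)g^2]$. Since $1\leq2g^2+2(g-1)^2$, we have shown that
\[
\one_{\{e\text{ is good}\}}\leq C\,\E_B\big[\vert\partial_\Lambda g\vert^2+V''(\eta_e)g^2+(g-1)^2\big].
\]
Take $g$ with $\E_\Lambda g=1$, apply $\E_\Lambda$ and use~\eqref{eq:poincare}.
\end{proof}

Let $\cut(S)$ denote the set of edges with exactly one endpoint in $S$.

\begin{lem}\label{lem:cut}
For every nonempty $S\subset\Lambda$ we have $\sum_{e\in\cut(S)}\lambda_e\geq c/(\vert\Lambda\vert v_\Lambda)$.
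\end{lem}

\begin{proof}
For each $e\in\cut(S)$ take $g_e$ with $\E_\Lambda g_e=1$. Put $\Sigma=\sum_eQ_e(g_e)$ and $g=\min_e\vert g_e\vert$. By~\eqref{eq:poincare},
\[
\E_\Lambda(1-g)^2\leq\sum_e\var_\Lambda g_e\leq Cv_\Lambda\Sigma .
\]
So either $\Sigma\geq c/v_\Lambda$, or $\E_\Lambda g\geq1/2$. In the second case we use~\eqref{eq:CR} for the conditional law, for which the same integration by parts is valid. Take $u=g\one_S$ and $F=h_x-h_o$ with $x\in S$. Since $\vert\partial_\Lambda g\vert^2\leq\sum_e\vert\partial_\Lambda g_e\vert^2$ and $g^2\leq g_e^2$, we get
\[
\frac14\leq v_\Lambda\,\E_\Lambda\Big[\vert S\vert\,\vert\partial_\Lambda g\vert^2+\sum_{e\in\cut(S)}V''(\eta_e)g^2\Big]\leq v_\Lambda\vert S\vert\,\Sigma .\qedhere
\]
\end{proof}

A family $(g_e)$ indexed by the edges is \emph{curl free} if its oriented sum around every unit square is zero. The following lemma is the main step. Set $A=5d+6$.

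\begin{lem}\label{lem:coercive}
There are random variables $R_e\in[1,L]$, functions of $h$, such that $\prob(R_e>t)\leq C\e^{-ct}$ for all $t$ and such that every curl free family of bounded Lipschitz functions $(g_e)$ satisfies
\[
\sum_e\E\big[\one_{\{R_e<L\}}R_e^{-A}g_e^2\big]\leq C\sum_e\E\big[\vert\partial g_e\vert^2+V''(\eta_e)g_e^2\big].
\]
If $g_e=\nabla_eu$ for some $u$, the indicator can be removed.
\end{lem}

\begin{proof}
Fix $e=(x,y)$ and an integer $R$ with $10r\leq R\leq L/10$. Let $\Lambda=x+\{-R,\dotsc,R\}^d$ and $k=\lfloor R/(10r)\rfloor$. The base points of a chain of length $k$ starting with $e$ stay within distance $0.3R$ of $x$, so the corresponding balls lie in $\Lambda$. Call an edge \emph{doubtful} if its $\prob_\Lambda$-probability of being good is less than $1/2$. Let $\mathcal G_R(e)$ be the event that
\begin{itemize}
\item $\E_\Lambda\eta_{e'}^2\leq R^2$ for every edge $e'$ meeting $\Lambda$, and
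\item no chain of length $k$ starting with $e$ consists only of doubtful edges.
\end{itemize}
This event depends only on the configuration outside $\Lambda$.

\emph{The event is likely.} If $\E_\Lambda\eta_{e'}^2>R^2$, then $\E_\Lambda[\eta_{e'}^2\one_{\{\vert\eta_{e'}\vert>R/2\}}]>1$. By Markov's inequality this has probability at most $C\e^{-cR}$. If all edges of a chain are doubtful, then with $\prob_\Lambda$-probability at least $1/4$ at least $k/4$ of them are not good. By Lemma~\ref{lem:peierls} the second condition therefore fails with probability at most $4\cdot2^{-k}$. Hence $\prob(\mathcal G_R(e))\geq1-C\e^{-cR}$.

\emph{On this event the endpoints of $e$ are connected.} Summing gradients along straight paths to the outside of $\Lambda$ gives $v_\Lambda\leq CR^{d+4}$. Call an edge $e'$ \emph{open} if $\lambda_{e'}\geq c_2R^{-3d-4}$, and \emph{closed} otherwise. If the constant $c_2$ is small enough, Lemmas~\ref{lem:good} and~\ref{lem:cut} show that
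\begin{enumerate}
\item[(a)] no chain of length $k$ starting with $e$ consists only of closed edges;
\item[(b)] for every nonempty $S\subset\Lambda$, some edge of $\cut(S)$ is open.
\end{enumerate}
We claim that an open path inside $\Lambda$ joins $x$ to $y$. The argument uses the cycle space, as in~\cite{timar}. Suppose the claim fails, and let $S$ be the open cluster of $x$ in $\Lambda$. The edges of $\cut(S)$ that lie inside $\Lambda$ are closed, and $e$ is one of them. Declare two of them adjacent if they belong to a common unit square of $\Lambda$, in which case their base points are at distance at most $2$. Let $\Gamma$ be the component of $e$.

Assume first that $\Gamma$ contains a sequence of adjacent edges leading from $e$ to a base point at distance more than $R/2$ from $x$. Put $e_1=e$, and let $e_{j+1}$ be the successor of the last edge in the sequence whose base point is within $2r$ of that of $e_j$. This produces a closed chain of length $k$, contradicting~(a).

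So $\Gamma$ does not touch the outermost layer of $\Lambda$. On each unit square of $\Lambda$ the family $\one_\Gamma\nabla\one_S$ either vanishes or coincides with $\nabla\one_S$. It is thus curl free, hence equal to $\nabla w$ for some function $w$ on the box $\Lambda$. The outermost layer is connected because $d\geq2$, so we may assume that $w=0$ there. The set $S'=\{w\neq0\}$ is nonempty since $\nabla_ew\neq0$, and $\cut(S')\subset\Gamma$. This contradicts~(b) and proves the claim.

\emph{Conclusion.} As $(g_e)$ is curl free, $g_e$ is the oriented sum of the $g_{e'}$ along a simple open path. This path has at most $CR^d$ edges and is fixed under $\prob_\Lambda$. By Cauchy--Schwarz and~\eqref{eq:cond},
\begin{equation}\label{eq:local}
\E[\one_{\mathcal G_R(e)}g_e^2]\leq CR^{4d+4}\sum_{e'\text{ meeting }\Lambda}\E\big[\vert\partial g_{e'}\vert^2+V''(\eta_{e'})g_{e'}^2\big].
\end{equation}
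Let $R_e$ be the smallest $R$ in the above range for which $\mathcal G_R(e)$ occurs, and let $R_e=L$ if there is none. It has the required tail. Multiply~\eqref{eq:local} by $R^{-A}$ and sum over $e$ and $R$. For a given $R$ each $e'$ is counted at most $CR^d$ times, and $\sum R^{-2}<\infty$. This proves the first assertion.

For the second one take $\Lambda=\T\setminus\{o\}$, for which there is no conditioning and $v_\Lambda\leq CL^{d+2}$. By Lemma~\ref{lem:cut} the edges with $\lambda_{e'}\geq cL^{-3d-4}$ meet every cut, so they connect $\T$. A gradient can be summed along any path. Hence for $g_e=\nabla_eu$ inequality~\eqref{eq:local} holds with $R=L$ and without the indicator, which takes care of the event $R_e=L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BL} and of the upper bound in Theorem~\ref{thm:main}]
We have $\sum_e\vert\partial\nabla_eu\vert^2\leq4d\sum_x\vert\partial u_x\vert^2$, so Lemma~\ref{lem:coercive} gives
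\[
\sum_e\E[R_e^{-A}(\nabla_eu)^2]\leq C\,\mathcal E(u).
\]
For $F=G(\eta)$ we have $\langle\partial F,u\rangle=\sum_e\partial_eG\,\nabla_eu$. Lemma~\ref{lem:HS} and Cauchy--Schwarz then yield
\begin{equation}\label{eq:weighted}
\var G\leq C\,\E\,\Theta,\qquad\text{where}\quad\Theta=\sum_eR_e^A(\partial_eG)^2 .
\end{equation}
The first inequality of Theorem~\ref{thm:BL} follows by H\"older's inequality.

For the second one assume that $\E G=0$ and $\sum_e\sup\vert\partial_eG\vert^2=1$. Then $\Vert\Theta\Vert_s\leq Cs^A$ for $s\geq1$. Let $s\geq4$ be a power of two and apply~\eqref{eq:weighted} to $G^{s/2}$, which is legitimate by truncation. We get
\[
\Vert G\Vert_s^s\leq\Vert G\Vert_{s/2}^s+Cs^2\,\Vert G\Vert_s^{s-2}\,\Vert\Theta\Vert_{s/2} .
\]
Thus $\Vert G\Vert_s^2\leq\Vert G\Vert_{s/2}^2+Cs^{A+2}$, and by induction $\Vert G\Vert_s^2\leq Cs^{A+2}$. Other values of $s$ follow by monotonicity of the norms.

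Finally, if $g=(-\Delta)^{-1}f$, then $\langle f,h\rangle=\sum_e\nabla_eg\,(\eta_e-p_e)$ and $\sum_e(\nabla_eg)^2=\langle f,(-\Delta)^{-1}f\rangle$. This gives the upper bound in Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tension}]
Let $\xi\in\R^d$ and $F=\sum_e\xi_eV'(\eta_e)$. Differentiating twice and using Lemma~\ref{lem:HS},
\[
L^d\,\partial_\xi^2\sigma_L=\sum_e\xi_e^2\,\E V''(\eta_e)-\var F=\inf_u\E\Big[\sum_x\vert\partial u_x\vert^2+\sum_eV''(\eta_e)(\nabla_eu-\xi_e)^2\Big].
\]
The family $g_e=\nabla_eu-\xi_e$ is curl free. Choose $i$ with $\xi_i^2\geq\vert\xi\vert^2/d$ and consider one of the $L^{d-1}$ closed lines of $\T$ in direction $i$. Along this line $\sum g_e=-L\xi_i$, so
\[
L^2\xi_i^2\leq\Big(\sum R_e^A\Big)\Big(\sum R_e^{-A}g_e^2\Big).
\]
If $L$ is large, then with probability at least $1/2$ we have $\sum R_e^A\leq CL$ and $R_e<L$ for all edges of the line. So each line contributes at least $cL\xi_i^2$ to the left-hand side in Lemma~\ref{lem:coercive}. It follows that $\partial_\xi^2\sigma_L\geq c\vert\xi\vert^2$.
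\end{proof}

\section{The matching lower bound}

For a smooth potential one would apply~\eqref{eq:CR} with the deterministic field $u=(-\Delta)^{-1}f$. This fails here, because $\E V''(\eta_e)$ need not stay bounded as $\varepsilon\to0$. Following an idea of Richthammer~\cite{richthammer}, also used in~\cite{MP}, we move clusters of nearly extremal edges rigidly.

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
Let $g=(-\Delta)^{-1}f$ and $N=\sum_e(\nabla_eg)^2$. Take a new small $\kappa$, let $a=a(\kappa)$ be as in~\eqref{eq:kappa}, and put
\[
\omega_e=\min\big(1,(\vert\eta_e\vert-a+\kappa)_+/\kappa\big).
\]
Given $h$, mark the edges independently, $e$ being marked with probability $\omega_e$. By Lemma~\ref{lem:product} and~\eqref{eq:kappa}, a self-avoiding path $\gamma$ is entirely marked with probability at most $\tau^{4\vert\gamma\vert}$, where $\tau=(C\kappa)^{1/4}$. Let $\mathcal C_x$ be the marked cluster of $x$, let $U_x$ be the average of $g$ over $\mathcal C_x$, and set $u_x=\E[U_x\mid h]$. This is a bounded Lipschitz function of $h$.

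Let $T_x=\max_{z\in\mathcal C_x}\vert g_z-g_x\vert$, and write $\nabla_\gamma g$ for the increment of $g$ along the last edge of $\gamma$. Summing over the self-avoiding paths of positive length that start at $x$,
\[
T_x\leq\sum_\gamma\one_{\{\gamma\text{ marked}\}}\vert\nabla_\gamma g\vert,\qquad\text{so}\qquad\Vert T_x\Vert_4\leq t_x:=\sum_\gamma\tau^{\vert\gamma\vert}\vert\nabla_\gamma g\vert .
\]
At most $(2d)^j$ paths of length $j$ have a given starting point, and the same holds for a given last edge. If $\tau\leq1/(4d)$, Cauchy--Schwarz therefore gives $\sum_xt_x^2\leq C\tau^2N$ with $C$ independent of $\kappa$. The same path counting gives $\E\vert\mathcal C_x\vert^2\leq C$. Since $\vert U_x-g_x\vert\leq T_x$, we can fix $\kappa$ so that
\[
\E\langle f,u\rangle=N+\sum_e\nabla_eg\;\E\nabla_e(U-g)\geq N/2 .
\]
By~\eqref{eq:CR} it is now enough to prove that $\mathcal E(u)\leq CN$. For $e=(y,z)$ put $s_e=t_y+t_z+\vert\nabla_eg\vert$, so that $\sum_es_e^2\leq CN$.

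The function $u_x$ is affine in each $\omega_e$. Its derivative is the conditional mean of the change in $U_x$ when $e$ is switched from unmarked to marked. This change vanishes unless $x\in\mathcal C_y\cup\mathcal C_z$, and it is bounded by the oscillation of $g$ on that union. Hence
\[
\sum_x\E\Big(\frac{\partial u_x}{\partial\omega_e}\Big)^2\leq4\,\E\big[\vert\mathcal C_y\cup\mathcal C_z\vert\,(T_y+T_z+\vert\nabla_eg\vert)^2\big]\leq Cs_e^2 .
\]
As $\omega_e$ is a $\kappa^{-1}$-Lipschitz function of $\eta_e$, we get $\sum_x\E\vert\partial u_x\vert^2\leq CN$.

Next, $\nabla_eU=0$ unless $\mathcal C_y\neq\mathcal C_z$, and this forces $\vert\eta_e\vert<a$. Therefore
\[
\vert\nabla_eU\vert\leq\one_{\{\vert\eta_e\vert<a\}}\Big(\vert\nabla_eg\vert+\sum_\gamma\one_{\{\gamma\text{ marked}\}}\vert\nabla_\gamma g\vert\Big),
\]
where $\gamma$ now starts at one endpoint of $e$ and avoids the other. For such a path, and also for the empty path, $\gamma\cup\{e\}$ has no cycle. Lemma~\ref{lem:product} and~\eqref{eq:kappa} give
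\[
\E\big[V''(\eta_e)\one_{\{\vert\eta_e\vert<a\}}\one_{\{\gamma\text{ marked}\}}\big]\leq2C_1V'(a)\,\tau^{4\vert\gamma\vert}\leq C\tau^{4\vert\gamma\vert}.
\]
By the inequalities of Jensen and Minkowski, $\E[V''(\eta_e)(\nabla_eu)^2]\leq Cs_e^2$. Summing over $e$ completes the proof.
\end{proof}

\section{An extension to zero boundary conditions}

Translation invariance was used in the upper bound only for Lemma~\ref{lem:force}, and at zero tilt symmetry can replace it. The rest of the work concerns the edges near the boundary.

\begin{proof}[Proof of Theorem~\ref{thm:box}]
Here $\eta=\nabla h$, and all fields $u$ vanish outside $D$. Lemma~\ref{lem:HS} holds on $\R^D$ with the same proof. We go through the other steps in order.

\emph{The product bound.} By Pr\'ekopa's theorem, the density of $\eta_e$ is $\e^{-V}$ times an even log-concave function, and such a function is nonincreasing in $\vert t\vert$. Since $\vert V'(t)\vert$ is nondecreasing in $\vert t\vert$,
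\[
\E\vert V'(\eta_e)\vert\leq\frac{\int\vert V'\vert\e^{-V}}{\int\e^{-V}}\leq C .
\]
Also $b_e=0$ by symmetry. Identify all sites outside $D$ to a single vertex and take it as the root. The proof of Lemma~\ref{lem:product} then applies to every set of edges with no cycle in the resulting graph.

\emph{Good edges.} Only edges meeting $D$ are considered. If the base point $x$ of $e$ is at distance more than $r$ from $D^c$, the definition is unchanged. Otherwise let $r'=Kr$, where $K$ is a large integer, and let $B_e=\{z\in D:\mathrm{dist}(x,z)<r'\}$. Keep the second condition, and replace the first one by $\vert h_z\vert\leq\beta(r'-3)$ for all $z$ at distance $r'$ from $x$. A failure at $z$ is witnessed by a fixed shortest path from $z$ to $D^c$, of length $j\leq r+r'$. By~\eqref{eq:theta}, for each sign of $h_z$ its mass is at most
\[
2^{-j}\e^{\theta\beta(j-r'+3)}\leq\e^{\theta\beta(r+3)}\,\e^{-\min(\log2,\,\theta\beta)(r+r')}\leq C2^{-r},
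\]
provided the constant $K$ is large enough. Every witness lies within distance $3r'$ of $x$ and has at most one vertex outside $D$. Hence Lemma~\ref{lem:peierls} holds with $3r'$ in place of $r$ in the definition of a chain.

\emph{Conductances.} For $\Lambda\subset D$ we condition on the heights outside $\Lambda$, and Lemma~\ref{lem:cut} is unchanged. In Lemma~\ref{lem:good}, for an edge of the new type, let $\psi_z$ be the median of $h_z$ and $\pm\beta(\mathrm{dist}(x,z)-3)_+$. This vanishes outside $D$. If both endpoints of $e$ are in $D$, the proof continues as before. If only one endpoint $z_0$ is in $D$, take
\[
\chi=\pm\Big(\one_{z_0}+\frac12\sum_{z\in D,\ z\sim z_0}\one_z\Big),
\]
with the sign for which $\nabla_e\chi=1$. All edges from $z_0$ to $D^c$ carry the gradient $\pm\eta_e$. On every other edge $\vert\nabla\chi\vert\leq\frac12$, and $\nabla\chi$ is supported within distance $3$ of $x$. So again every gradient affected by $t$ stays in $[-\beta,\beta]$, and the rest of the proof applies.

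\emph{Connectivity.} Repeat the proof of Lemma~\ref{lem:coercive} in $\Z^d$ for $g_e=\nabla_eu$, with $3r'$ in place of $r$ and no upper limit on $R$, conditioning on the heights outside $\Lambda\cap D$. Edges that do not meet $D$ are declared open, which is harmless because $\nabla u=0$ on them. Every site of $\Lambda\setminus D$ is joined to the outermost layer of $\Lambda$ by a straight path of such edges. So $w$ vanishes on $\Lambda\setminus D$, the set $S'$ lies in $\Lambda\cap D$, and Lemma~\ref{lem:cut} applies to it.

We obtain variables $R_e$ with exponential tails such that $\sum_e\E[R_e^{-A}(\nabla_eu)^2]\leq C\mathcal E(u)$. This gives~\eqref{eq:weighted}, and the conclusions follow as in Section~\ref{sec:upper}, with $g=(-\Delta_D)^{-1}f$.
\end{proof}

\end{document}
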